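\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}

\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sI}{\mathscr I}
\newcommand{\sJ}{\mathscr J}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sS}{\mathscr S}
\newcommand{\sU}{\mathscr U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bH}{\mathbb H}
\newcommand{\sExt}{\mathscr{E}\!\mathit{xt}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
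\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\begin{document}

\title[Regularity of smooth threefolds and fourfolds]{The Eisenbud--Goto bound for smooth threefolds and fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove the Eisenbud--Goto regularity conjecture for smooth complex projective varieties of dimension three and four: a nondegenerate such variety of degree $d$ and codimension $e$ is $(d-e+1)$-regular. This extends the theorem of Pinkham and Lazarsfeld for surfaces, and replaces Kwak's bounds $d-e+2$ and $d-e+5$ by the optimal one. In the method of general projections, the loss comes from lines meeting the variety in four or five points. We show that it is compensated by sections of adjoint line bundles.
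\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical theorem of Castelnuovo asserts that the surfaces of degree $d-2$ cut out a complete linear series on a smooth nondegenerate space curve of degree $d$. Statements of this kind are now expressed through the Castelnuovo--Mumford regularity $\reg(X)$ of a variety $X\subset\bP^N$. This is the least integer $m$ such that
$$
H^i\bigl(\bP^N,\sI_X(m-i)\bigr)=0\qquad\text{for all } i\geq 1 .
$$
Eisenbud and Goto \cite{EG84} proposed an extension of Castelnuovo's bound to all dimensions. For singular varieties it was disproved by McCullough and Peeva \cite{MP18}. The smooth case reads as follows.

\begin{conjecture}[Regularity conjecture for smooth varieties]\label{conj:EG}
Let $X\subset \bP^N$ be a smooth, connected, nondegenerate complex projective variety of degree $d$ and codimension $e$. Then $\reg(X)\leq d-e+1$.
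\end{conjecture}

For curves this is a theorem of Gruson, Lazarsfeld and Peskine \cite{GLP83}. For surfaces it is due to Pinkham \cite{Pin86} and Lazarsfeld \cite{Laz87}. For threefolds it was obtained by Ran when $N\geq 9$ \cite{Ran90} and by Kwak when $N=5$ \cite{Kwa99}. To our knowledge, the best bounds valid for all smooth threefolds and fourfolds were those of Kwak \cite{Kwa98}, namely
$$
\reg(X)\leq d-e+2 \quad (\dim X=3),\qquad\qquad \reg(X)\leq d-e+5\quad (\dim X=4).
$$
Niu and Park \cite{NP22} extended the first of these to threefolds with rational singularities. In arbitrary dimension, Bertram, Ein and Lazarsfeld \cite{BEL91} gave the bound $e(d-1)+1$.

Our main result settles Conjecture~\ref{conj:EG} in dimensions three and four.

\begin{theorem}\label{thm:main}
Let $X\subset\bP^N$ be a smooth, connected, nondegenerate complex projective variety of dimension $3$ or $4$, of degree $d$ and codimension $e\geq1$. Then
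$$
\reg(X)\leq d-e+1 .
$$
In particular, the homogeneous ideal of $X$ is generated in degrees at most $d-e+1$.
\end{theorem}

The bound is attained by varieties of minimal degree, and whenever a line meets $X$ in a finite scheme of length $d-e+1$. By results of Noma and of Kwak and Park (Theorem~\ref{thm:NKP}), what has to be shown is that the hypersurfaces of degree $d-e$ cut out a complete linear system on $X$.

We start from Lazarsfeld's method \cite{Laz87}, as developed by Kwak \cite{Kwa98,Kwa00}. It gives the desired bound when the fibres of a general projection $X\to\bP^{n+1}$, $n=\dim X$, impose independent conditions on quadrics. For $n\leq 4$ this fails exactly at the fibres containing four collinear points. Such fibres force one to use a cubic, and possibly a quartic, and these increase the resulting bound.

Two ingredients allow us to remove this loss. The first is that a section of $K_X+(n-t)H$, where $H$ is the hyperplane class, defines a map from $\sO(t)$ to the sheaf that governs the projection. If this map splits locally at the bad fibres, it lowers the bound by $t$, whatever its behaviour elsewhere. The cohomological statements behind this are given in Section~\ref{sect:sheaves}, and the splitting is established in Section~\ref{sect:splitting}. The second ingredient is a study of the families of quadrisecant lines that are met by a general centre of projection. It is carried out in Section~\ref{sect:lines}, by infinitesimal arguments in the tradition of \cite{Ran90}.

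Scrolls over curves carry none of the required adjoint sections, and we treat them separately in Section~\ref{sect:scrolls}. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sect:proof}.

\section{Definitions and background}

A hypersurface of degree $d$ has regularity $d$. We may therefore work in the following setting throughout.

\begin{setup}
Let $\bP^N$ be the space of lines in a complex vector space $V$. Let $X\subset\bP^N$ be smooth, connected and nondegenerate, of dimension $n\in\{3,4\}$, degree $d$ and codimension $e\geq 2$. We write $H$ for the hyperplane class and set
$$
c:=d-e-1 .
$$
The affine cone over a linear space $L\subset\bP^N$ is denoted by $\hat L$, and the embedded tangent space at $x\in X$ by $T_xX$.
\end{setup}

\subsection{Regularity}
A coherent sheaf $\sF$ on a projective space is \emph{$m$-regular} if $H^i(\sF(m-i))=0$ for all $i\geq1$. A $0$-regular sheaf is globally generated and has a finite \emph{linear resolution} $L_\bullet\to\sF$, in which $L_i$ is a sum of copies of $\sO(-i)$. Exterior powers of $0$-regular vector bundles are $0$-regular; see \cite[Sect.~1.8]{Laz04}.

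We call $X$ \emph{$k$-normal} if $H^0(\sO_{\bP^N}(k))\to H^0(\sO_X(k))$ is surjective. The inequality $\reg(X)\leq k+1$ holds if and only if $X$ is $k$-normal and $\sO_X$ is $k$-regular.

\begin{theorem}[\cite{Nom14}, \cite{KP20}]\label{thm:NKP}
The sheaf $\sO_X$ is $(d-e)$-regular.
\end{theorem}

\subsection{General projections}
Let $U$ be the open subset of the Grassmannian that parametrizes the linear spaces $\Lambda\cong\bP^{e-2}$ disjoint from $X$. For $\Lambda\in U$, let $P_\Lambda\cong\bP^{n+1}$ be the space of linear spaces $\Pi\cong\bP^{e-1}$ containing $\Lambda$. The projection $f:X\to P_\Lambda$ is finite, and its fibre over $\Pi$ is the scheme $X\cap\Pi$. We say that this fibre has \emph{type} $(m_1,\dots,m_s)$ if these are the lengths of its connected components.

In our dimensions, Mather's transversality theorem takes the following form.

\begin{theorem}[\cite{Mat73}; see also \cite{Kwa98}]\label{thm:Mather}
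Let $\Lambda\in U$ be general. The set of $\Pi\in P_\Lambda$ whose fibre has type $(m_1,\dots,m_s)$ is empty or of dimension $n+1-\sum(2m_i-1)$. If the fibre over $\Pi$ is reduced, then the tangent hyperplanes to the branches of $f(X)$ at $\Pi$ are linearly independent.
\end{theorem}

Thus the fibres of length at least four are those of type $(1,1,1,1)$, over a set of dimension at most $n-3$, and, when $n=4$, finitely many fibres of type $(2,1,1)$ or $(1,1,1,1,1)$. We also recall that a scheme of length at most five fails to impose independent conditions on quadrics if and only if it meets some line in length at least four \cite[Lem.~34]{BGI11}.

\subsection{Secants and tangencies}

\begin{theorem}[\cite{Zak93}, \cite{Bar70}]\label{thm:Zak}
The following statements hold.
\begin{enumerate}
\item\label{zak:sec} The secant variety satisfies $\dim\Sec X\geq\min\{N,\frac32n+1\}$.
\item\label{zak:tan} For a linear space $\Theta\subsetneq\bP^N$, the set $\{x\in X: T_xX\subset\Theta\}$ is empty or of dimension at most $\dim\Theta-n$.
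\item\label{zak:lin} If $e\leq n-1$, then $H^1(\sO_X)=0$. In this case $X$ is moreover linearly normal, unless it is an isomorphic projection to $\bP^7$ of the Segre variety $\bP^2\times\bP^2\subset\bP^8$.
\end{enumerate}
\end{theorem}

We also use Terracini's lemma, the linearity of the general fibre of a Gauss map \cite{Zak93}, and the fact that a general linear section of complementary dimension of an irreducible nondegenerate variety consists of reduced points in linearly general position \cite[Ch.~III]{ACGH}.

\subsection{Adjoint bundles}
The next proposition collects results of Sommese \cite{Som86} and of Sommese and Van de Ven \cite{SV87}. By a \emph{scroll over a curve} we mean a $\bP^{n-1}$-bundle over a smooth curve whose fibres are linearly embedded.

\begin{proposition}[Existence of adjoint sections]\label{prop:adj}
Assume that $X$ is not a scroll over a curve. Then $K_X+(n-1)H$ is globally generated. If $n=4$ and $H^0(K_X+2H)=0$, then one of the following holds.
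\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a morphism from $X$ onto a surface whose general fibre is a plane.
\item There is a morphism from $X$ onto a curve whose general fibre is a smooth quadric threefold.
\item $X$ is the blow-up of $\bP^4$ at a finite, possibly empty, set of points, and $H$ is the class of the quadrics through these points.
\item $K_X\sim-3H$.
\end{enumerate}
In case \textup{(d)}, if $e\geq4$, then $X$ is the Segre variety $\bP^2\times\bP^2\subset\bP^8$.
\end{proposition}

\begin{proof}
Since $e\geq2$, the variety $X$ is neither linear nor a quadric, and global generation is proved in \cite{SV87}. Let $n=4$. By \cite[Sect.~7.3]{BS95}, outside the four listed cases $(X,H)$ has a first reduction $\rho:X\to X'$ on which $K_{X'}+2H'$ is nef. Here $\rho$ is the blow-up of a smooth fourfold at finitely many points, $H'$ is ample, and $H=\rho^*H'-\sum E_i$.

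The images in $X'$ of general linear sections of $X$ give a smooth threefold $T\in|H'|$ and a smooth surface $S\in|H'|_T|$, with $K_T+S$ nef. The pseudoeffectivity of the logarithmic second Chern class gives, by \cite[Prop.~6.2]{RT23},
$$
24\cdot\chi(T,K_T+S)\geq S\cdot(K_T+S)\cdot(K_T+2S).
$$
The right-hand side is positive unless $K_T+S\equiv0$, in which case $T$ is Fano and $K_T+S\sim0$. By Kodaira vanishing, $K_T+S$ has a nonzero section, and this section lifts to $K_{X'}+2H'$. Hence $K_X+2H=\rho^*(K_{X'}+2H')+\sum E_i$ is effective.

The last assertion follows from Fujita's classification \cite{Fuj90}: a del Pezzo fourfold has $h^0(H)=d+3$ and $d\leq6$, with equality only for $\bP^2\times\bP^2$.
\end{proof}

\section{Vanishing and interpolation for the sheaves of a projection}\label{sect:sheaves}

\subsection{Regular sheaves of projective dimension one}
Let $\sF$ be a coherent sheaf on $\bP^m$, $m\geq2$, whose stalks have projective dimension at most one. The locus where it is not locally free is $\Sing\sF=\supp\sExt^1(\sF,\sO)$.

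For vector bundles, the first part of the next lemma is the argument of \cite{Laz87}. The second part is in the spirit of the interpolation theorem of Chardin and Philippon for isolated components \cite{CP99}. It requires nothing of the other components of $\Sing\sF$.

\begin{lemma}[Vanishing and interpolation]\label{lem:regular}
Assume in addition that $\sF$ is $0$-regular, of rank $r\geq1$ and with $c_1(\sF)=\gamma$. Let $\sJ$ be the annihilator of $\sExt^1(\sF,\sO)$.
\begin{enumerate}
\item\label{reg:van} If $\Sing\sF$ is finite, then $H^1(\sF^*(t))=0$ for all $t\geq\gamma-1$.
\item\label{reg:int} Let $z$ be an isolated point of $\Sing\sF$. Then there is a form of degree $\gamma-1$ which has any prescribed class modulo $\sJ$ at $z$, and lies in $\sJ$ at all other points.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a resolution $0\to\sE_1\to\sE_0\to\sF\to0$ by vector bundles. The product $\bigwedge^r\sE_0\otimes\det\sE_1\to\det\sE_0$ induces a map $\bigwedge^r\sF\to\sO(\gamma)$, which is an isomorphism off $\Sing\sF$. Its image is $\sJ_0(\gamma)$, where $\sJ_0\subset\sJ$ is the zeroth Fitting ideal of $\sExt^1(\sF,\sO)$.

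Let $L_\bullet\to\sF$ be a linear resolution, and let $L^{(a)}_\bullet$ be the antisymmetric part of the complex $L_\bullet^{\otimes a}$. Its zeroth homology is $\bigwedge^a\sF$, and its higher homology is supported on $\Sing\sF$. Each $L_i^{(a)}$ is a sum of copies of $\sO(-i)$. As $H^{i+1}(\sO(t-i))=0$ for $i\geq0$ and $t\geq-1$, we have
\begin{equation}\label{eq:hyper}
\bH^1\bigl(L^{(a)}_\bullet(t)\bigr)=0\qquad\text{for } t\geq-1 .
\end{equation}

For \ref{reg:van}, consider the map $L^{(r-1)}_\bullet\to\bigwedge^{r-1}\sF\to\sF^*(\gamma)$. Its cone lies in nonpositive cohomological degrees and has cohomology sheaves of finite length. Every twist of the cone therefore has $\bH^1=0$, and the assertion follows from \eqref{eq:hyper}.

For \ref{reg:int}, let $M$ be the cone of $L^{(r)}_\bullet(-1)\to\sO(\gamma-1)$. By \eqref{eq:hyper}, the map $H^0(\sO(\gamma-1))\to\bH^0(M)$ is surjective. The cohomology sheaves of $M$ are supported on $\Sing\sF$, which is the disjoint union of $\{z\}$ and a closed set. Accordingly $M\cong M_z\oplus M'$ in the derived category, and
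$$
\bH^0(M_z)=(\sO/\sJ_0)_z\otimes\sO(\gamma-1).
$$
Any form mapping to $(a,0)\in\bH^0(M_z)\oplus\bH^0(M')$ has class $a$ at $z$ and lies in $\sJ_0$ elsewhere.
\end{proof}

\begin{definition}
A map $s:\sU\to\sF$ from a vector bundle is \emph{split at} a point $z$ if $\sF^*\to\sU^*$ is surjective at $z$. Equivalently, $s$ has a left inverse near $z$. This is an open condition on $z$.
\end{definition}

\begin{remark}\label{rem:quotient}
Let $\sF$ be as in Lemma~\ref{lem:regular}, and let $\sU=\bigoplus\sO(t_a)$ with all $t_a\geq1$. If $s:\sU\to\sF$ is split at some point, then it is injective. The quotient $\sF/\sU$ is again $0$-regular and of projective dimension at most one, and $\sExt^1(\sF/\sU,\sO)\to\sExt^1(\sF,\sO)$ is surjective. This map is an isomorphism wherever $s$ is split.
\end{remark}

\subsection{The sheaves attached to a projection}

\begin{notation}\label{not:F}
Let $\Lambda\in U$, and let $\sS$ be the tautological bundle on $P_\Lambda$, with fibre $\hat\Pi$ at $\Pi$. Then $\sS^*\cong\sO(1)\oplus\sO^{e-1}$. Set $\sA:=f_*\sO_X(2)$ and
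$$
\sB_2:=\Sym^2\sS^*\cong\sO(2)\oplus\sO(1)^{e-1}\oplus\sO^{\binom e2},\qquad \sB_3:=\sB_2\oplus\sO(-1),\qquad\sB_4:=\sB_3\oplus\sO(-2).
$$
Evaluation of quadrics defines $\varphi_2:\sB_2\to\sA$. Given a linear form $w\in V^*$, we extend $\varphi_2$ to maps $\varphi_j:\sB_j\to\sA$ by using $w^3$ on $\sO(-1)$ and $w^4$ on $\sO(-2)$. We put
$$
\sC_j:=\coker\varphi_j,\qquad Z:=\supp\sC_2,\qquad Z':=\supp\sC_3 .
$$
\end{notation}

Let $K_j$ be the complex $[\sB_j\to\sA]$ in degrees $0$ and $1$. The sheaf $\sA$ is Cohen--Macaulay of codimension one, and $\sExt^1(\sA,\sO)\cong f_*\omega_X(n)$. Hence the derived dual of $K_j$ is a sheaf $\sF_j$ of projective dimension at most one, which fits into an exact sequence
\begin{equation}\label{eq:F}
0\longrightarrow\sB_j^*\longrightarrow\sF_j\longrightarrow f_*\omega_X(n)\longrightarrow0 .
\end{equation}
By biduality we have $\sF_j^*=\ker\varphi_j$ and $\sExt^1(\sF_j,\sO)=\sC_j$. There is an exact sequence
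\begin{equation}\label{eq:sigma}
0\longrightarrow\sO(1)\xrightarrow{\ \sigma\ }\sF_3\longrightarrow\sF_2\longrightarrow0 .
\end{equation}
Since $c_1(\sB_2)=e+1$ and $c_1(f_*\omega_X(n))=d$, the first Chern classes of $\sF_2$, $\sF_3$ and $\sF_4$ are $c$, $c+1$ and $c+3$.

\begin{lemma}[cf.~\cite{Laz87}, \cite{Kwa00}]\label{lem:0reg}
Each $\sF_j$ is $0$-regular, and $h^0(\sF_j^*)=h^0(\sI_X(2))$. If $X$ is linearly normal and $H^1(\sO_X)=0$, then moreover $H^i(\sF_j(-1-i))=0$ for $1\leq i\leq n$.
\end{lemma}

\begin{proof}
Let $1\leq i\leq n+1$ and $a=n+1-i$. By Serre duality, $H^i(\sF_j(-i))$ is dual to $\bH^a(K_j(-1-a))$. For $a=0$ this is the kernel of $V^*\to H^0(\sO_X(1))$. For $a=1$ it is the cokernel of $\bC\to H^0(\sO_X)$. For $2\leq a\leq n$ it is $H^{a-1}(\sO_X(1-a))$. All these groups vanish, the last ones by Kodaira vanishing.

Similarly $H^i(\sF_j(-1-i))$ is dual to $\bH^a(K_j(-a))$. This group is $H^0(\sI_X(2))$, $H^1(\sI_X(1))$ and $H^1(\sO_X)$ for $a=0$, $1$ and $2$ respectively, and it is zero for $3\leq a\leq n$.
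\end{proof}

We have $H^0(\sA(c-1))=H^0(\sO_X(d-e))$, and the sections of $\sB_j(c-1)$ map to restrictions of forms of degree $d-e$. This gives the following criterion.

\begin{lemma}[A criterion for normality]\label{lem:criterion}
The variety $X$ is $(d-e)$-normal in each of the following cases.
\begin{enumerate}
\item\label{crit:1} For some $j$ we have $\sC_j=0$ and $H^1(\sF_j^*(c-1))=0$.
\item\label{crit:2} We have $H^1(\sF_3^*(c-1))=0$, and multiplication by $w^4$ induces a surjection $H^0(P_\Lambda,\sO(c-3))\to H^0(\sC_3(c-1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $H^1(\sF_j^*(c-1))=0$, then every section of $\sA(c-1)$ that maps to zero in $\sC_j(c-1)$ lifts to $\sB_j(c-1)$. Both assertions follow.
\end{proof}

Applied directly to $\sF_3$, Lemma~\ref{lem:regular} falls short of the vanishing in \ref{crit:2} by one twist. The next proposition recovers this twist.

\begin{proposition}[Compensating for the cubic]\label{prop:cubic}
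Assume that $Z'$ is finite, and that there is a map $s:\sO(1)\to\sF_2$ which is split at every point of $Z$. Then $H^1(\sF_3^*(c-1))=0$.
\end{proposition}

\begin{proof}
Lift $s$ through \eqref{eq:sigma} to $\tilde s:\sO(1)\to\sF_3$. Let $W\subset P_\Lambda$ be the reduced closed subscheme where $s$ is not split. Off $W$, the map $\tilde s-\lambda\sigma$ is split for every $\lambda\in\bC$.

As $W\cap Z=\emptyset$, the sequence \eqref{eq:sigma} is a sequence of vector bundles near $W$, and $s|_W=0$. Therefore $\tilde s|_W=\psi\cdot\sigma|_W$ for a regular function $\psi$ on $W$. Since $W$ is projective, $\psi$ takes only finitely many values. For any other value of $\lambda$, the map $\tilde s-\lambda\sigma$ is split everywhere.

Its cokernel $\sG$ is $0$-regular, with $c_1(\sG)=c$ and $\Sing\sG=Z'$, by Remark~\ref{rem:quotient}. Lemma~\ref{lem:regular}\ref{reg:van} gives $H^1(\sG^*(c-1))=0$. We conclude by the exact sequence $0\to\sG^*\to\sF_3^*\to\sO(-1)\to0$.
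\end{proof}

\section{Families of quadrisecant lines}\label{sect:lines}

A line $\ell\not\subset X$ is \emph{quadrisecant} if $X\cap\ell$ has length at least four, and \emph{$5$-secant} if this length is at least five. By Theorem~\ref{thm:Mather} and the remarks following it, for general $\Lambda$ the assignment $\ell\mapsto\langle\Lambda,\ell\rangle$ is a bijection from the set of quadrisecant lines meeting $\Lambda$ to $Z$, and $\dim Z\leq n-3$.

\begin{definition}[Admissible families]
An irreducible, locally closed set $\cL$ of quadrisecant lines is \emph{admissible} if a general $\Lambda\in U$ meets a member of $\cL$. We write $Y_\cL\subset\bP^N$ for the closure of the union of its members.
\end{definition}

The incidence variety
$$
I_\cL:=\{(\Lambda,\ell)\in U\times\cL:\ \Lambda\cap\ell\neq\emptyset\}
$$
is irreducible, of dimension $\dim U+\dim\cL-(n+1)$. If $\cL$ is admissible, then $I_\cL$ dominates $U$. It follows that
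\begin{equation}\label{eq:dimL}
\dim Y_\cL\geq n+2\qquad\text{and}\qquad n+1\leq\dim\cL\leq2n-2 .
\end{equation}
Moreover, a general member of $\cL$ meets a centre $\Lambda$ to which Theorem~\ref{thm:Mather} applies. In particular it contains at least three distinct points of $X$, and meets $X$ in length four or five. An admissible family of $5$-secant lines can exist only for $n=4$, and then it has dimension five.

\begin{lemma}[Projection from a quadrisecant line]\label{lem:birational}
Assume that $e\geq3$, and let $\ell$ be a general member of an admissible family $\cL$. Then the projection from $\ell$ maps $X$ birationally onto its image in $\bP^{N-2}$.
\end{lemma}

\begin{proof}
Let $T$ be the variety of triples $(y,y',p)$ of distinct collinear points with $y,y'\in X$. It is irreducible of dimension $2n+1$. We write $T_p$ for its fibre over $p\in\bP^N$.

Suppose that the lemma fails. For general $y\in X$, the plane $\langle\ell,y\rangle$ then contains another point $y'\in X\setminus\ell$, and the line $yy'$ meets $\ell$. So some irreducible component of $\bigcup_{p\in\ell}T_p$ dominates $X$ through $y$. There are two cases.

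Assume first that, for general $\ell$, this component dominates $\ell$. Then $\dim T_p\geq n-1$ for general $p\in Y_\cL$. By \eqref{eq:dimL}, the part of $T$ over $Y_\cL$ has dimension at least $2n+1$. It is thus all of $T$, and $\Sec X=Y_\cL$ has dimension $n+2$. This contradicts Theorem~\ref{thm:Zak}\ref{zak:sec}.

Otherwise there is an irreducible locally closed set $\Sigma\subset\bP^N$, meeting the general member of $\cL$, such that $T_p$ dominates $X$ for all $p\in\Sigma$. Near a general point $(p,y)\in\Sigma\times X$, and using affine representatives, we find a nowhere zero holomorphic function $\lambda(p,y)$ such that $y'=y+\lambda p$ lies on $X$. Differentiating in $y$ and in $p$ gives
$$
T_yX\subset\langle T_{y'}X,p\rangle\qquad\text{and}\qquad T_p\Sigma\subset\langle T_{y'}X,p\rangle .
$$
As $X$ is not a cone, $p\notin T_yX$. Hence $\langle T_{y'}X,p\rangle=\langle T_yX,p\rangle$. By Terracini's lemma, the join of $\overline\Sigma$ and $X$ has dimension $n+1$. This join contains $Y_\cL$, which contradicts \eqref{eq:dimL}.
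\end{proof}

\begin{lemma}[Tangent spaces along an extremal family]\label{lem:tangent}
Let $n=4$ and $m\in\{4,5\}$. Let $\cL$ be an admissible family of dimension $10-m$, consisting of $5$-secant lines if $m=5$. Then a general $\ell\in\cL$ meets $X$ in $m$ reduced points $x_1,\dots,x_m$, and the spaces $T_{x_i}X$ span a linear space $\Theta(\ell)\cong\bP^6$.

More precisely, let $T_i$ be the image of $\hat T_{x_i}X$ in $V/\hat\ell$. There is a basis $v_1,\dots,v_5$ of $\hat\Theta(\ell)/\hat\ell$ such that $T_i=\langle v_j: j\neq i\rangle$, and
$$
T_\ell\cL=\{b\in\Hom(\hat\ell,V/\hat\ell):\ b(x_i)\in T_i\text{ for all } i\}.
$$
If $\lambda_j\in\hat\ell^*$ is an equation of $x_j$, this space is spanned by the $\lambda_j\otimes v_j$ with $j\leq m$, together with $\hat\ell^*\otimes v_5$ when $m=4$.
\end{lemma}

\begin{proof}
Take a general $(\Lambda,\ell)\in I_\cL$ and put $\Pi=\langle\Lambda,\ell\rangle$. By Theorem~\ref{thm:Mather}, the fibre over $\Pi$ consists of $m$ reduced points. For $m=4$ we use here that $\Pi$ is a general point of a curve in $Z$. The map $V/\hat\ell\to V/\hat\Pi\cong\bC^5$ sends the $T_i$ isomorphically onto independent hyperplanes $\overline T_i$. Choose a basis of $\bC^5$ with $\overline T_i=\langle\bar v_j:j\neq i\rangle$.

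The space displayed in the statement contains $T_\ell\cL$. It embeds in the space of maps $\bar b:\hat\ell\to\bC^5$ with $\bar b(x_i)\in\overline T_i$, which has dimension $10-m$. All three spaces are therefore isomorphic.

If $\bar v\in\overline T_i$ for all $i\neq j$, then $\lambda_j\otimes\bar v$ lifts to some $b\in T_\ell\cL$. The vector $b(x_j)\in T_j$ projects to zero, and so vanishes. Hence $b=\lambda_j\otimes v$, where $v$ lifts $\bar v$ and lies in $T_i$ for all $i\neq j$. This provides the vectors $v_j$. For $m=4$, the lifts of $\bar v_5$ obtained from $j=1$ and $j=2$ agree, as both lie in $T_3$.
\end{proof}

\begin{corollary}\label{cor:generate}
Let $\Lambda$ be general, and then let $w$ be general. The set $Z'$ consists of the finitely many points $\langle\Lambda,\ell\rangle$, where $\ell$ is a $5$-secant line meeting $\Lambda$. Moreover $\sC_4=0$.
\end{corollary}

\begin{proof}
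Only finitely many points of $\Lambda$ lie on quadrisecant lines. This is clear for admissible families of dimension $n+1$. In the remaining case, $n=4$ and $\dim\cL=6$. Lemma~\ref{lem:tangent} then shows that $\Theta(\ell)$ is the tangent space to $Y_\cL$ at a general point of $\ell$. Thus $\dim Y_\cL=6$ and $\Lambda\cap Y_\cL$ is finite.

Choose $w$ nonzero at these finitely many points. Then $w$ induces an affine coordinate on $\ell\setminus\Lambda$, for every quadrisecant line $\ell$ meeting $\Lambda$. If $X\cap\ell$ has length four, then the quadrics and $w^3$ span the functions on the fibre over $\langle\Lambda,\ell\rangle$, which has length at most five. If $X\cap\ell$ has length five, they span a hyperplane, to which $w^4$ does not belong. We conclude by Nakayama's lemma.
\end{proof}

For the special fourfolds of Proposition~\ref{prop:adj}, the largest families do not occur.

\begin{proposition}[Quadrisecant lines of special fourfolds]\label{prop:special}
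Let $n=4$. Assume that $X$ is as in case \textup{(a)} of Proposition~\ref{prop:adj} with $e\geq3$, or as in case \textup{(b)} or \textup{(c)} with $e\geq4$. Then every admissible family has dimension five. In particular, $Z$ is finite for general $\Lambda$.
\end{proposition}

\begin{proof}
Suppose that $\cL$ is admissible of dimension six. We use the notation of Lemma~\ref{lem:tangent} at a general $\ell$, and write $\omega_1,\dots,\omega_5$ for the basis dual to the $v_j$. Near $\ell$, the $x_i$ and $\Theta$ are holomorphic maps on $\cL$. Identifying $T_i$ with $\hat T_{x_i}X/\bC x_i$, we have $dx_i(b)=b(x_i)$. So each $x_i$ is a general point of $X$.

\smallskip
\noindent\emph{Step 1. (The second fundamental forms).}
Let $D\subset V^*$ be the space of linear forms vanishing on $\Theta=\Theta(\ell)$, so that $\dim D=e-2$. For $h\in D$, let $q_i^h$ be the corresponding second fundamental form of $X$ at $x_i$, a symmetric form on $T_i$. For $b\in T_\ell\cL$, the derivative $d\Theta(b)$ is a map $\hat\Theta\to V/\hat\Theta$. Differentiating the inclusion $T_{x_i}X\subset\Theta$ shows that $h\circ d\Theta(b)$ vanishes on $\hat\ell$ and that
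\begin{equation}\label{eq:II}
h\circ d\Theta(b)|_{T_i}=q_i^h\bigl(b(x_i),\,\cdot\,\bigr).
\end{equation}

Take $b=\lambda_j\otimes v$ with $v\in\langle v_j,v_5\rangle$. By \eqref{eq:II} for $i=j$, the form $h\circ d\Theta(b)$ is a multiple of $\omega_j$. Write it as $a_j(h)\omega_j$ for $v=v_j$, and as $a'_j(h)\omega_j$ for $v=v_5$. For $i\neq j$, symmetry gives
$$
a_j'(h)=\lambda_j(x_i)\,q_i^h(v_5,v_j)=a_j(h)\,\omega_j(v_5)=0 .
$$
Consequently
\begin{equation}\label{eq:diag}
q_i^h=\sum_{j\leq4,\ j\neq i}\frac{a_j(h)}{\lambda_j(x_i)}\,\omega_j^2 .
\end{equation}

Let $J:=\{j\leq4: a_j\neq0\text{ in }D^*\}$, and let $\Phi$ be the germ at $\ell$ of the fibre of the map $\Theta$. It is smooth, and its tangent space is spanned by $\hat\ell^*\otimes v_5$ and the $\lambda_j\otimes v_j$ with $j\leq 4$, $j\notin J$. The map $\Theta$ is not constant, because $X\not\subset\bP^6$. Hence $J\neq\emptyset$. For $i\in J$, the space $\Theta$ is tangent to $X$ along $x_i(\Phi)$, which has dimension $5-|J|$. Theorem~\ref{thm:Zak}\ref{zak:tan} yields $|J|\geq3$.

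We may thus assume that $J\supset\{1,2,3\}$. For general $h\in D$, the form $q_4^h$ then has rank three and kernel $\langle v_5\rangle$. If $|J|=4$, the same is true of every $q_i^h$.

\smallskip
\noindent\emph{Step 2. (Case (a)).}
Let $\pi$ be the given morphism to a surface, and let $P_i$ be its fibre through $x_i$. Let $l_i$ be the line through $x_i$ in the direction $v_5\in T_i$. All the $l_i$ lie in the plane $\langle\ell,v_5\rangle$. The tangent plane of $P_i$ is isotropic for $q_i^h$. If this form has rank three, the tangent plane contains its kernel, so that $l_i\subset P_i$.

If $|J|=4$, then $P_1$ and $P_2$ meet, because $l_1$ and $l_2$ do. Then $P_1=P_2$ contains $\ell$, which is impossible.

Let $|J|=3$. Since $\Theta$ is the Gauss map of $Y_\cL$, the lines of $\Phi$ lie in a linear Gauss fibre $R=\langle\ell,v_4,v_5\rangle\cong\bP^3$. As $v_4\notin T_4$, we have
\begin{equation}\label{eq:R}
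R\cap P_4=R\cap T_{x_4}X=l_4 .
\end{equation}
The Zariski closure of $x_1(\Phi)$ is an irreducible surface $S\subset R\cap X$, along which $\Theta$ is tangent to $X$. It does not dominate the base of $\pi$, since otherwise $\Theta$ would contain a general fibre of $\pi$, and hence $X$. So all nonempty fibres of $\pi|_S$ have positive dimension. Now $S$ meets $l_4$ inside $R$, and therefore $S\cap P_4=l_4$. But then the surface $S\subset R\cap X$ passes through $x_4$, contradicting \eqref{eq:R}.

\smallskip
\noindent\emph{Step 3. (Case (b)).}
Let $Q$ be the quadric fibre through $x_4$. Since $\Theta\supset T_{x_4}Q$, the forms $h\in D$ vanishing on $Q$ make up a subspace $D_0$ of codimension at most one. The restriction of $q_4^h$ to the tangent space of $Q$ is zero for $h\in D_0$, and nondegenerate otherwise.

A form of rank three cannot vanish on a hyperplane. Hence $D_0\neq D$, and $v_5$ is transversal to $Q$. As $v_5$ lies in the kernel of every $q_4^h$, we obtain $D_0=\{h:q_4^h=0\}$. By \eqref{eq:diag}, each of $a_1,a_2,a_3$ has kernel $D_0$. If $4\in J$, the same argument at $x_1$ shows that $a_4$ has this kernel too. In all cases
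$$
D_0=\{h\in D:\ h\circ d\Theta(b)=0\text{ for all } b\in T_\ell\cL\}.
$$
This space depends only on the tangent space to the image of the map $\Theta$, so it is constant along $\Phi$. The curve $x_4(\Phi)$ has direction $v_5$, so the quadric fibres meeting it cover an open subset of $X$. Every $h\in D_0$ vanishes on all of them. Thus $D_0=0$ and $e=3$, contrary to our assumption.

\smallskip
\noindent\emph{Step 4. (Case (c)).}
A general $h\in D$ defines a quadric in $\bP^4$ that is singular at the images of $x_1,\dots,x_4$. Its rank is that of $q_4^h$, namely three. The four points therefore lie on a line in $\bP^4$. The strict transform of this line is an irreducible curve of degree at most two on $X$, meeting $\ell$ in four points. It must coincide with $\ell$, which is impossible.
\end{proof}

\section{Splitting of adjoint sections}\label{sect:splitting}

Let $t\geq1$ and $\eta\in H^0(\omega_X(n-t))$. The bundle $\sB_2^*(-t)$ has neither $H^0$ nor $H^1$. Hence $\eta$ lifts uniquely through \eqref{eq:F} to a map
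$$
s_\eta:\sO(t)\longrightarrow\sF_2 .
$$
The aim of this section is to prove the following statement.

\begin{proposition}[Splitting at the bad fibres]\label{prop:split}
Fix nonzero adjoint sections as below, and let $\Lambda\in U$ be general.
\begin{enumerate}
\item\label{split:one} Assume that $e\geq4$, or that $e=3$ and all admissible families have dimension $n+1$. For $\eta\in H^0(\omega_X(n-1))$, the map $s_\eta$ is split at every point of $Z$.
\item\label{split:two} Assume that $n=4$ and $e\geq4$. Let $\eta_1,\eta_2\in H^0(\omega_X(3))$ be linearly independent, or let $\eta_1\in H^0(\omega_X(2))$ and $\eta_2=\xi\eta_1$ with $\xi\in V^*$. Then the map $(s_{\eta_1},s_{\eta_2})$ is split at every point of $Z'$.
\end{enumerate}
\end{proposition}

We verify the splitting for special centres, whose fibres contain additional points of $X$, and then use openness. For this we let $\Lambda$ vary. Let
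$$
\cP:=\{(\Lambda,\Pi):\ \Lambda\in U,\ \Pi\in P_\Lambda\}\longrightarrow U .
$$
The projections form a finite morphism $U\times X\to\cP$. The constructions of $\sA$, $\sB_2$ and $\sF_2$ make sense on $\cP$, and they commute with restriction to the $P_\Lambda$, because $\sA$ is flat over $U$. The sequence \eqref{eq:F} holds on $\cP$, with its last term twisted by a line bundle from $U$. So the $s_\eta$ are defined locally over $U$, and the locus where a given collection of them is split is open in $\cP$. Splitting on $\cP$ at $(\Lambda,\Pi)$ implies splitting on $P_\Lambda$ at $\Pi$.

\begin{lemma}[Additional points give splittings]\label{lem:local}
Let $(\Lambda,\Pi)\in\cP$ and let $\ell\subset\Pi$ be a quadrisecant line. Assume that, as schemes,
$$
X\cap\Pi=(X\cap\ell)\sqcup\{y_1,\dots,y_m\},
$$
where the $y_b$ are reduced points, linearly independent modulo $\hat\ell$. Assume further that one of the following holds.
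\begin{enumerate}
\item\label{loc:4} The scheme $X\cap\ell$ has length four.
\item\label{loc:5} The line $\ell$ is a general member of an admissible family $\cL$ of $5$-secant lines, and $\Pi\cap\Theta(\ell)=\ell$.
\end{enumerate}
If $\eta_1,\dots,\eta_k$ are adjoint sections and the matrix $(\eta_a(y_b))$ has rank $k$, then $(s_{\eta_1},\dots,s_{\eta_k})$ is split at $(\Lambda,\Pi)\in\cP$.
\end{lemma}

The values $\eta_a(y_b)$ are computed by trivializing $\sO(1)$ with an equation of $\Lambda$ in $\Pi$.

\begin{proof}
Let $(R,\fm)$ be the analytic local ring of $\cP$ at $(\Lambda,\Pi)$. We trivialize $\sO(1)\subset\sS^*$, so that local sections of $\sS^*$ become affine linear functions on the spaces $\Pi'\setminus\Lambda'$. Choose such functions $x,u_1,\dots,u_m$ so that, at the closed point, $x$ is a coordinate on $\ell$, the $u_a$ vanish on $\ell$, and $u_a(y_b)=\delta_{ab}$.

The stalk of $\sA$ is a product $A\times A_1\times\dots\times A_m$, where $A$ corresponds to $X\cap\ell$ and $A_b\cong R/(\tau_b)$ corresponds to $y_b$. Let $G\subset A$ be the image of $\sB_2$.

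\begin{claim}\label{claim:square}
Let $u$ be one of the $u_a$. After adding to $u$ an element of $\fm+\fm x$, we have $u^2\in\fm G$ in $A$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:square}.}
Note that $1,x,x^2,u,xu\in G$.

In case \ref{loc:4}, the module $A$ is generated by $1,x,x^2,x^3$, and $u\in\fm A$. After the allowed modification, $u=\alpha x^2+\beta x^3$ in $A$, with $\alpha,\beta\in\fm$. The module $A/G$ is generated by $x^3$. From $u\in G$ we see that $\beta$ annihilates it, and then from $xu\in G$ that $\alpha$ does. Hence $uA\subset G$, and
$$
u^2=\alpha\,(x^2u)+\beta\,(x^3u)\in\fm G .
$$

In case \ref{loc:5}, we have $A=\prod_{i=1}^5R/(t_i)$. As $\Pi\cap\Theta(\ell)=\ell$, Lemma~\ref{lem:tangent} shows that the $dt_i$ are independent. So $\Delta:=\{t_1=\dots=t_5=0\}$ is a smooth germ of codimension five. It contains the pairs $(\Lambda',\Pi')$ for which $\Pi'$ contains a member of $\cL$ close to $\ell$. Containing a given line is a condition of codimension ten, and such a member of $\cL$ is determined by $\Pi'$. These pairs therefore form a germ of codimension five, which must be $\Delta$.

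Consequently the five points remain collinear along $\Delta$. We can then modify $u$ so that it vanishes on them, that is, $u\in\sum t_jA$. Each $t_jA$ is generated by $t_j,t_jx,t_jx^2,t_jx^3$, since it involves only four factors of $A$. After a further modification,
$$
u=\sum_jt_j(\alpha_jx^2+\beta_jx^3),\qquad\alpha_j,\beta_j\in R .
$$
For $i\neq j$ we have $t_it_jA=t_it_j\langle1,x,x^2\rangle\subset\fm G$. The image of $t_jA$ in $A/\fm G$ is generated by $t_jx^3$. From $t_ju\in\fm G$ we see that $t_j\beta_j$ annihilates this image, and then from $t_jxu\in\fm G$ that $t_j\alpha_j$ does. Hence
$$
u^2\equiv\sum_jt_j^2(\alpha_jx^2+\beta_jx^3)^2\equiv0\pmod{\fm G}.
$$
This proves the claim.

\smallskip
By the claim, each $u_a^2$ is congruent modulo $\fm\sB_2$ to a local section of $\sB_2$ whose image in $A$ is zero. The matrix of values of these sections at the $y_b$ is the identity. Taking $R$-linear combinations, we obtain local sections $Q_1,\dots,Q_m$ of $\sB_2$ such that $\varphi_2(Q_b)$ is the idempotent of the factor $A_b$.

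Each $Q_b$ defines a morphism of complexes $[R\to R/(\tau_b)]\to K_2$. Its dual is a map from the stalk of \eqref{eq:F} to the sequence
$$
0\longrightarrow R\longrightarrow\tau_b^{-1}R\longrightarrow\tau_b^{-1}R/R\longrightarrow0,
$$
which on the last terms is the projection of $f_*\omega_X$ to its component at $y_b$. We thus get maps $\rho_b:\sF_2\to\tau_b^{-1}R\cong R$ such that $\rho_b(s_\eta)\equiv\kappa_b\cdot\eta(y_b)$ modulo $\fm$, with constants $\kappa_b\neq0$ independent of $\eta$. The rank assumption now provides a left inverse.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
\emph{Step 1. (Reduction to a general line).}
Consider the pairs $(\Lambda,\ell)$ where $\ell$ meets $\Lambda$ and is quadrisecant in part \ref{split:one}, or $5$-secant in part \ref{split:two}. Call such a pair \emph{bad} if the map in question is not split at $(\Lambda,\langle\Lambda,\ell\rangle)\in\cP$. This is a closed condition.

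Suppose that an irreducible component of the bad locus dominates $U$. A dense open subset $\cL$ of its image in the Grassmannian of lines is then admissible, and the component has codimension at most $\dim\cL-(n+1)$ in $I_\cL$. For general $\ell\in\cL$ we are thus in one of two situations.
\begin{itemize}
\item[(A)] All $\Lambda\in U$ meeting $\ell$ are bad.
\item[(B)] We are in part \ref{split:one}, with $n=4$, $e\geq4$ and $\dim\cL=6$. For some $p\in\ell\setminus X$, the bad centres contain a divisor of $\{\Lambda\in U:p\in\Lambda\}$.
\end{itemize}

\smallskip
\noindent\emph{Step 2. (Special fibres).}
The projection from $\ell$ extends to a morphism on the blow-up of $X$ along $X\cap\ell$. By Lemma~\ref{lem:birational}, this morphism is birational onto a nondegenerate variety $X_\ell\subset\bP^{N-2}$ of codimension $e-2\geq1$. A general $L\cong\bP^{e-2}$ in $\bP^{N-2}$ meets $X_\ell$ in a reduced set $\Gamma$ in linearly general position. Any $e-2$ points of $\Gamma$ are images of general points of $X$. The morphism is an isomorphism over a neighbourhood of $\Gamma$, and $L$ misses the image of the exceptional divisor.

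A hyperplane $L'\subset L$ corresponds to a linear space $\Pi\cong\bP^{e-1}$ containing $\ell$. The curvilinear scheme $X\cap\ell$ is a local complete intersection in $X$. As the equations of $\Pi$ have no common zero on the exceptional divisor, they generate its ideal locally. So we have an equality of schemes
$$
X\cap\Pi=(X\cap\ell)\sqcup(\Gamma\cap L') .
$$

\smallskip
\noindent\emph{Step 3. (Excluding (A)).}
Take for $L'$ the span of $e-2$ points $y_1,\dots,y_{e-2}$ of $\Gamma$, and for $\Lambda$ a general hyperplane of $\Pi$. Since the $y_b$ are general points of $X$, we have $\Pi\cap\Theta(\ell)=\ell$ when $\ell$ is $5$-secant. For the same reason $\eta(y_1)\neq0$ in part \ref{split:one}.

In part \ref{split:two} we have $e-2\geq2$, and the matrix $(\eta_a(y_b))$ has rank two. When $\eta_2=\xi\eta_1$, this holds because the equation of $\Lambda$ in $\Pi$ is general. By Lemma~\ref{lem:local}, the pair $(\Lambda,\ell)$ is not bad.

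\smallskip
\noindent\emph{Step 4. (Excluding (B)).}
Here $X\cap\ell$ has length four and $\dim L\geq2$. Fix $y_1\in\Gamma$ and take a general pencil of hyperplanes $L'\subset L$ through $y_1$. No three points of $\Gamma$ are collinear, so each member of the pencil contains at most one further point of $\Gamma$. Let $\Pi_\mu$, $\mu\in\bP^1$, be the corresponding linear spaces.

The union of the $\Pi_\mu$ meets $X$ in a finite set. Choose a hyperplane of $\bP^N$ through $p$ that avoids this set, and let $\Lambda_\mu$ be its intersection with $\Pi_\mu$. All the $\Lambda_\mu$ lie in $U$, and none of them is bad, by Lemma~\ref{lem:local} and $\eta(y_1)\neq0$. They form a complete curve in the Grassmannian of centres through $p$. Such a curve meets every divisor of this Grassmannian, which contradicts (B).
\end{proof}

\section{A normality result for scrolls over curves}\label{sect:scrolls}

For scrolls we follow the method of \cite{GLP83}, which was applied to them by Bertin \cite{Ber02} and by Niu and Park \cite{NP17}. The bound in \cite{NP17} contains an extra term depending on the genus of the base. We avoid it by computing the homology of the relevant complex on the fibres of the scroll.

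\begin{proposition}\label{prop:scroll}
If $X$ is a scroll over a curve, then $X$ is $(d-e)$-normal.
\end{proposition}

\begin{proof}
Let $\pi:X\to C$ be the scroll structure and $g$ the genus of $C$. Put $m:=d-e+1$, and let $M$ be the kernel of the surjection $V^*\otimes\sO_C\to\pi_*\sO_X(1)$.

\smallskip
\noindent\emph{Step 1. (A linear presentation).}
The bundle $M^*$ has rank $e+1$ and degree $d$. It is globally generated and has no trivial quotient. Any nonzero bundle with these two properties has a nonzero section with a zero. By induction, $M^*$ has a filtration whose quotients are line bundles of positive degree. The sum of any two of these degrees is at most $d-(e-1)=m$. A general line bundle $A$ of degree $g-1+m$ therefore satisfies
$$
h^0(A)=m,\qquad H^1(M\otimes A)=H^1({\textstyle\bigwedge^2}M\otimes A)=0 .
$$

In $\bP^N\times C$, the variety $X$ is the zero scheme of a regular section of $\sO(1)\boxtimes M^*$. Twisting its Koszul resolution by $A$ and pushing forward, we get an exact sequence on $\bP^N$:
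$$
\sO(-1)^a\longrightarrow\sO^m\longrightarrow\pi^*A\longrightarrow0 .
$$
Hence $X$, embedded in $\bP^N\times\bP^{m-1}$ as the graph of $|\pi^*A|$, is the zero scheme of a section of $\sO(1,1)^a$. Let $\sN$ be the normal bundle of this embedding, and let $\sQ:=\sO(1,1)^a|_X/\sN$ be the excess bundle, of rank $\rho$.

Let $K_\bullet$ be the Koszul complex of the section, twisted by $\sO(m-1,0)$. Its $i$-th homology is the bundle $\bigwedge^i\sQ^*\otimes\sO_X(m-1)$. The term $K_i$ is a sum of copies of $\sO(m-1-i,-i)$, so the K\"unneth formula gives $H^i(K_i)=0$ for $i\geq1$. Thus $H^0(\sO_{\bP^N}(m-1))$ surjects onto $\bH^0(K_\bullet)$. In turn, $\bH^0(K_\bullet)$ surjects onto $H^0(\sO_X(m-1))$ provided that
\begin{equation}\label{eq:scroll}
H^{i+1}\bigl(X,{\textstyle\bigwedge^i}\sQ^*\otimes\sO_X(m-1)\bigr)=0\qquad\text{for } i\geq1 .
\end{equation}

\smallskip
\noindent\emph{Step 2. (Restriction to the fibres).}
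Let $F\cong\bP^{n-1}$ be a fibre of $\pi$. The bundle $N_{X/\bP^N}(-1)|_F$ is the cokernel of a map $\sO(-1)\to\sO^{e+1}$, and $\sN(-1)|_F$ is an extension of it by $\sO(-1)^{m-1}$. So $\sN(-1)|_F$ is $1$-regular of degree $2-m$, and $\sQ(-1)|_F$ is $0$-regular of degree $m-2$. It follows that
$$
{\textstyle\bigwedge^i}\sQ^*\otimes\sO_F(m-1)\cong{\textstyle\bigwedge^{\rho-i}}\bigl(\sQ(-1)|_F\bigr)\otimes\sO_F(1-i)
$$
is $(i-1)$-regular. Its cohomology vanishes in degrees $i$ and $i+1$. Since $C$ is a curve, the Leray spectral sequence gives \eqref{eq:scroll}.
\end{proof}

\section{The regularity bound}\label{sect:proof}

One case remains to be prepared. It covers the small codimensions, where a fibre has too little room for additional points. It rests on the improved regularity in Lemma~\ref{lem:0reg}, which Kwak exploited in codimension two \cite{Kwa99,Kwa00}.

\begin{proposition}[Linearly normal regular varieties]\label{prop:linnormal}
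If $X$ is linearly normal and $H^1(\sO_X)=0$, then $X$ is $(d-e)$-normal.
\end{proposition}

\begin{proof}
Choose $\Lambda$ and $w$ as in Corollary~\ref{cor:generate}. If $Z=\emptyset$, we apply Lemma~\ref{lem:regular}\ref{reg:van} and Lemma~\ref{lem:criterion}\ref{crit:1} to $\sF_2$. So assume that $Z\neq\emptyset$.

Let $\kappa:=h^0(\sI_X(2))$. As $\sF_j$ is globally generated and $h^0(\sF_j^*)=\kappa$, we can write $\sF_j=\sO^\kappa\oplus\sG_j$ with $H^0(\sG_j^*)=0$. The set $\Sing\sG_2=Z$ is nonempty of codimension at least four. It is defined by the maximal minors of a map of vector bundles with cokernel $\sG_2$, so its codimension is at most $\operatorname{rank}\sG_2+1$. Hence $\sG_2$ has rank at least three, and the vector bundle $\sG_4$ has rank $\rho\geq5$.

By Lemma~\ref{lem:0reg} and the vanishing of $H^0(\sG_4^*)$, the bundle $\sG_4(-1)$ is $0$-regular. Its first Chern class is $c+3-\rho$. Lemma~\ref{lem:regular}\ref{reg:van} gives $H^1(\sG_4^*(t))=0$ for $t\geq c+3-\rho$, and in particular for $t=c-1$. We conclude by Lemma~\ref{lem:criterion}\ref{crit:1}.
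\end{proof}

\subsection{Proof of Theorem~\ref*{thm:main}}
By Theorem~\ref{thm:NKP}, it suffices to show that $X$ is $(d-e)$-normal. We may assume that neither Proposition~\ref{prop:scroll} nor Proposition~\ref{prop:linnormal} applies. Then $K_X+(n-1)H$ is globally generated. By Theorem~\ref{thm:Zak}\ref{zak:lin}, we are in one of the following cases.
\begin{itemize}
\item[(I)] $n=3$ and $e\geq3$.
\item[(II)] $X\subset\bP^7$ is an isomorphic projection of $\bP^2\times\bP^2$.
\item[(III)] $n=4$ and $e\geq4$.
\end{itemize}
The adjoint sections used below are chosen first. We then take $\Lambda$ and $w$ general.

\smallskip
\noindent\emph{Step 1. (The cubic).}
Let $0\neq\eta\in H^0(\omega_X(n-1))$. In cases (I) and (II), all admissible families have dimension $n+1$, by \eqref{eq:dimL} and Proposition~\ref{prop:special}. So in all three cases Proposition~\ref{prop:split}\ref{split:one} shows that $s_\eta$ is split along $Z$. Proposition~\ref{prop:cubic} gives
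$$
H^1(\sF_3^*(c-1))=0 .
$$

In case (I) we have $Z'=\emptyset$ by Theorem~\ref{thm:Mather}. The same holds in case (II). Indeed, the Segre variety is cut out by quadrics, so a plane cannot meet it in a finite scheme of length at least five. These two cases are now settled by Lemma~\ref{lem:criterion}\ref{crit:1}.

\smallskip
\noindent\emph{Step 2. (The quartic).}
We are left with case (III), and may assume that $Z'\neq\emptyset$. We construct a $0$-regular sheaf $\sG$ of positive rank and projective dimension at most one, with the following properties:
\begin{itemize}
\item $c_1(\sG)=c-2$;
\item the points of $Z'$ are isolated in $\Sing\sG$;
\item $\sC_3$ is a quotient of $\sExt^1(\sG,\sO)$.
\end{itemize}

Suppose first that there is a nonzero $\eta_1\in H^0(\omega_X(2))$, and let $\eta_2=\xi\eta_1$ for a nonzero linear form $\xi$. Lift $(s_{\eta_1},s_{\eta_2})$ through \eqref{eq:sigma} to a map $\sO(2)\oplus\sO(1)\to\sF_3$. By Proposition~\ref{prop:split}\ref{split:two}, this map is split along the finite set $Z'=\Sing\sF_3$. By Remark~\ref{rem:quotient}, we can take
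$$
\sG:=\sF_3/\bigl(\sO(2)\oplus\sO(1)\bigr).
$$

Suppose next that $H^0(\omega_X(2))=0$. The Segre variety in $\bP^8$ is covered by Proposition~\ref{prop:linnormal}. So $K_X+3H$ is not trivial, and $X$ is as in case (a), (b) or (c) of Proposition~\ref{prop:adj}. By Proposition~\ref{prop:special}, the set $Z=\Sing\sF_2$ is finite. Being globally generated and nontrivial, $\omega_X(3)$ has two independent sections. They define a map $\sO(1)^2\to\sF_2$ that is split along $Z'$, again by Proposition~\ref{prop:split}\ref{split:two}. Since $\sC_3$ is a quotient of $\sC_2$, we can take
$$
\sG:=\sF_2/\sO(1)^2 .
$$

Now apply Lemma~\ref{lem:regular}\ref{reg:int} to $\sG$ at each point of $Z'$. It shows that the forms of degree $c-3$ on $P_\Lambda$ take all possible values on the finite scheme defined by the annihilator of $\sC_3$. The sheaf $\sC_3$ is generated by $w^4$, because $\sC_4=0$. Therefore the map
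$$
H^0(P_\Lambda,\sO(c-3))\xrightarrow{\ w^4\ }H^0(\sC_3(c-1))
$$
is surjective. By Lemma~\ref{lem:criterion}\ref{crit:2}, the variety $X$ is $(d-e)$-normal. \qed

\begin{remark}[Higher dimensions]
The restriction $n\leq4$ is used through the shape of the fibres in Theorem~\ref{thm:Mather}. For $n=5$, the quadrisecant lines may account for a surface in $P_\Lambda$ and the $5$-secant lines for a curve, and one must also allow for fibres with six points on a conic. Our arguments do not establish Conjecture~\ref{conj:EG} in that case.
\end{remark}

\end{document}
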